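# LOCAL THOMAS-FERMI THEORY FOR QUANTUM DOTS

Claude

*Autonomous unpublished manuscript*

**Abstract:** Lieb, Solovej and Yngvason showed that magnetic Thomas-Fermi (TF) theory gives the energy and the macroscopic mean density of a quantum dot with many electrons. We prove that the theory remains correct down to the distance between neighboring electrons. In every $N$-electron ground state, a disc of radius $r\gg N^{-1/2}$ contains, with high probability, the TF number of electrons up to $o(Nr^2)$. The condition on $r$ is optimal. Three points deserve mention. 1. The result is uniform in the magnetic field and in the position of the disc, so partially filled Landau levels and the edge of the dot are included. 2. The energy needed to add a single electron is also given by TF theory, with a field-independent error. 3. The proof rests on monotonicity inequalities satisfied by the exact ground state.

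## I. INTRODUCTION

A quantum dot is a small two-dimensional pool of electrons held in a semiconductor by a gate potential. In a strong magnetic field, TF theory predicts that the pool divides into strips of two kinds. In the incompressible strips a whole number of Landau levels is filled. In the compressible strips one level is partly filled, and electrostatics alone fixes the density. We ask on what length scale this picture describes the true ground state.

Consider a dot of unit size with $N$ electrons.

- The total energy is of order $N^2$, and the exchange-correlation energy is of order $N^{3/2}$.
- In a compressible strip, the charge in a disc of radius $r$ can be rearranged at no cost in kinetic energy. The Coulomb cost is of order $N^2r^3$, which is less than $N^{3/2}$ once $r\ll N^{-1/6}$.
- The distance between electrons, $N^{-1/2}$, is far smaller. Even a two-term expansion of the total energy is therefore too coarse for our question.

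We use the model and units of [LSY1]. On $\bigwedge^nL^2(\mathbf R^2;\mathbf C^2)$ let
$$H_n=\sum_{j=1}^n\big((h_B)_j+Nv(x_j)\big)+\sum_{i<j}|x_i-x_j|^{-1},\tag{1.1}$$
$$h_B=(i\nabla-A)^2+g_*S^zB-(1-|g_*|/2)B\ \ge0,\qquad A(x)=\tfrac12B(-x^2,x^1).\tag{1.2}$$
The field is $B=\beta N$, where $\beta\in[0,\infty)$ may depend on $N$ in any way. The coupling constant $\kappa$ of [LSY1] is absorbed in $v$. The ground state energy is $E_n$. Our interest is in $n=N$, and when $n$ varies the potential and the field stay fixed.

We assume that $v\ge0$ is $C^2$, tends to infinity, and has polynomially bounded second derivatives. This includes the parabolic dot. It is somewhat stronger than the $C^{1,\alpha}$ condition used in the proofs in [LSY1]. We need no symmetry, convexity or nondegeneracy assumption.

The main theorem of [LSY1], proved in detail in [LSY2] and reviewed in [YJ], says that $E_N=E^{\rm TF}+o(N^2)$ uniformly in $\beta$, and that the normalized mean density converges weakly. Later work on large fermion systems treats general interactions and other field regimes [FLS, FM, PD] and gives rates of convergence [CE]. Pointwise convergence of the density is known in Hartree-Fock theory [NN].

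Laws valid down to the interparticle distance are known for *classical* Coulomb and Riesz gases [PR, AS, PS]. The closest is that of Peilen and Serfaty [PS], which covers the interaction $|x|^{-1}$ in the plane, in the bulk of a nondegenerate droplet. For wave functions of Laughlin type, local upper bounds on the density are proved in [LRY]. We know of no earlier local law for the ground states of (1.1).

The results are stated in Sect. II. Sects. III and IV control the electrostatic potential. Sect. V contains the main new inequality, and Sect. VI completes the proof.

We write $a\lesssim b$ for $a\le Cb$, where $C$ depends only on $v$ and $g_*$, and also on $\beta_0$ when $\beta\ge\beta_0$ is assumed. The plane is the subset $z=0$ of $\mathbf R^3=\{X=(x,z)\}$, and $\nabla'$ is the horizontal gradient. Discs and balls are $\mathbb D_r(y)$ and $\mathbb B_r(y)$. We set $W(X)=|X|^{-1}$ and, for functions or measures, $D_af=f(\cdot+a)-f$ with $a\in\mathbf R^2$.

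## II. THOMAS-FERMI THEORY AND THE LOCAL LIMIT THEOREM

The integrated density of states of $h_\beta$ is $d(e)=e_+/2\pi$ if $\beta=0$. Otherwise
$$d(e)=\frac{\beta}{2\pi}\,\#\{(k,\varsigma):k=0,1,\dots,\ \varsigma=0,1,\ (2k+\varsigma|g_*|)\beta\le e\}.$$
In both cases $d(e-)\ge e/4\pi$ and $|d(e)-e_+/2\pi|\lesssim\beta$. We write
$$\sigma\sim e\quad\text{if}\quad d(e-)\le\sigma\le d(e).$$
This monotone relation is the subdifferential of the kinetic energy density $j_\beta(\sigma)$, with $j_\beta(0)=0$. The TF functional is
$$\mathcal E(\sigma)=\int j_\beta(\sigma)+\int v\sigma+\tfrac12\int\sigma\,W*\sigma .$$

We use the following facts from [LSY1, Sect. II] and [LSY2]. The functional is strictly convex. For each $\lambda\ge0$ it has a unique nonnegative minimizer of mass $\lambda$, and this satisfies
$$\sigma(x)\sim e(x):=\mu-v(x)-W*\sigma(x)\quad\text{a.e.},\tag{2.1}$$
where $\mu$ is the chemical potential. Equivalently, $\sigma$ minimizes $\mathcal E(\sigma)-\mu\int\sigma$.

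The minimum energy is convex and superlinear in $\lambda$. Thus every $\mu\ge0$ determines a solution $\sigma_\mu$, and its mass $\lambda(\mu)$ is nondecreasing. Define $\mu^{\rm TF}$ by $\lambda(\mu^{\rm TF})=1$ and put $\rho^{\rm TF}=N\sigma_{\mu^{\rm TF}}$.

Let $\psi$ be *any* normalized ground state of $H_N$. Expectation with respect to $|\psi|^2$ is denoted by $\mathbb E$, and $\hat\rho=\sum_j\delta_{x_j}$. The relative excess charge in a disc is the random variable
$$\mathcal D(y,r)=\frac1{Nr^2}\Big(\#\{j:x_j\in\mathbb D_r(y)\}-\int_{\mathbb D_r(y)}\rho^{\rm TF}\Big).$$

**1. THEOREM (Convergence of the density on all scales).** *For every $\epsilon>0$ there is a $C_\epsilon$ such that*
$$\mathbb E|\mathcal D(y,r)|\le\epsilon\quad\text{whenever}\quad C_\epsilon N^{-1/2}\le r\le1,\tag{2.2}$$
*for all $N$, all $B\ge0$ and all $y\in\mathbf R^2$. More precisely, let $N^{-1/2}\le r\le1$.*

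*(a) For each $\beta_0>0$ there is a $\theta_0>0$ such that $\mathbb E\,\mathcal D(y,r)^2\lesssim(Nr^2)^{-\theta_0}$ for all $\beta\ge\beta_0$.*

*(b) For $0\le\beta\le1$, $\ \mathbb E|\mathcal D(y,r)|\lesssim(Nr^2)^{-1/48}+\beta^{1/2}$.*

Statement (2.2) follows from (a) and (b) by taking $\beta_0$ small. The scale is optimal, because the electron count is an integer while the TF charge of a disc can be a half-integer. We do not claim that the exponents are optimal.

**2. THEOREM (Addition energy and potential).** *Uniformly in $B\ge0$,*
$$|E_{N+1}-E_N-N\mu^{\rm TF}|\lesssim N^{3/4}.\tag{2.3}$$
*Moreover, for all $y\in\mathbf R^2$ and $z\ge N^{-1/2}$,*
$$\big(\mathbb E\,|W*(\hat\rho-\rho^{\rm TF})(y,z)|^2\big)^{1/2}\lesssim N^{7/8}.\tag{2.4}$$

The chemical potential and the electrostatic potential in the dot are themselves of order $N$.

We need some regularity of the TF solution. Locally, (2.1) is a two-phase thin obstacle problem, and results like part (c) below can be found in [ALP, CF]. Since we need uniformity in $\beta$, we give a direct proof by the weighted hole-filling method for the Signorini problem (cf. [UN]).

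**3. LEMMA (Regularity).** *Fix $\mu_{\max}$. Let $0\le\mu\le\mu_{\max}$, $\sigma=\sigma_\mu$ and $U=W*\sigma$.*

*(a) Uniformly in $\beta$, $\sigma$ is supported in a fixed disc, $\sigma\lesssim1$, and $|\nabla U|\lesssim1$ on $\mathbf R^3$.*

*(b) The chemical potential is a bounded Lipschitz function of $\lambda\in[\frac12,2]$, uniformly in $\beta$.*

*(c) If $\beta\ge\beta_0>0$, then $\sigma$ and $\nabla'U$ are uniformly bounded in $C^\alpha(\mathbf R^2)$ for some $\alpha=\alpha(\beta_0)\in(0,1)$.*

*Proof.* (a) By (2.1), $\sigma$ vanishes where $v>\mu$, and $\sigma\lesssim1+\beta$. Let $\varphi=\vartheta(\mu-v)$, where $\vartheta\ge0$ is a smooth compactly supported cutoff equal to 1 on $\{v\le\mu_{\max}\}$. Then $\sigma\sim\varphi-U$.

The harmonic extension of $\varphi-U$ to $z>0$ has $z$-derivative $P_z*(2\pi\sigma-\sqrt{-\Delta}\,\varphi)$, where $P_z$ is the Poisson kernel. Suppose $\beta>\|\sqrt{-\Delta}\,\varphi\|_\infty$. Near a positive maximum of $\varphi-U$ we would have $2\pi\sigma\ge\beta$, so the extension would increase with $z$. This is impossible, and hence $\varphi-U\le0$. Thus $\sigma$ lives on the set where $\varphi-U$ attains its maximum 0. The same argument at Lebesgue points gives $2\pi\sigma\le\|\sqrt{-\Delta}\,\varphi\|_\infty$. Therefore $\sigma\lesssim1$ for every $\beta$, and $|\partial_zU|\lesssim1$.

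At points of the plane where $D_aU>|a|\,\|\nabla\varphi\|_\infty$, monotonicity gives $D_a\sigma\le0$. So $D_aU$ is subharmonic on the bounded open subset of $\mathbf R^3$ where this inequality holds. That set must be empty, which bounds $\nabla'U$.

(b) The minimum energy is convex and nonnegative. It is bounded on $[0,3]$, because $j_\beta(\sigma)\le2\pi\sigma^2$. This bounds the chemical potential. For a minimizer $\sigma$, the trial function $\sigma(\cdot/t)$ has mass $t^2\lambda$, and by (a) its energy has a bounded second derivative in $t$ near $t=1$. A convex function that is touched from above at every point by parabolas of bounded curvature has a Lipschitz derivative.

(c) For $z\ge0$ put $\tau(X)=\varphi(x)-U(X)$. Then $\Delta\tau=\Delta\varphi$ and $|\nabla\tau|\lesssim1$. On the plane, $\partial_z\tau=2\pi\sigma$ and $\sigma\sim\tau$. Take any point of the plane as origin, and let $r\le4$.

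Let $w=D_a\tau/|a|-c$. We take $c=0$ in general, but allow any bounded constant $c$ if $\sigma$ is constant on $\mathbb D_r$. In both cases $w\,\partial_zw\ge0$ on compact subsets of $\mathbb D_r$ for small $a$. Also, $\Delta w$ is the divergence of a bounded horizontal field. Test this equation with $\zeta w$, where $\zeta\ge0$ is smooth, even in $z$, and compactly supported in $\mathbb B_r$. This gives
$$\int_{z>0}\zeta|\nabla w|^2\le\int_{z>0}w^2\Delta\zeta+C\int(\zeta+|\nabla\zeta|).$$
Choose $\zeta$ to be a cutoff times $(|X|^2+\epsilon^2)^{-1/2}$, and let $a$ and $\epsilon$ tend to zero. The equation for $\tau$ controls $\partial_z^2\tau$. With $J(r)=r^{-1}\int_{\mathbb B_r^+}|\nabla^2\tau|^2$ we obtain
$$\sum_{m\ge1}J(2^{-m}r)\lesssim r^{-3}\int_{\mathbb B_r^+}|\nabla'\tau-\mathbf c|^2+r,\tag{2.5}$$
where the vector $\mathbf c$ is subject to the same rule as $c$.

We claim that $\mathbf c$ can be chosen so that the right side is $\lesssim J(2r)+r$ for $r\le1$. Let $p=(p',p_z)$ be the mean of $\nabla\tau$ on $\mathbb B_{2r}^+$. By the Poincaré and trace inequalities, the mean square of $\nabla\tau-p$ is $\lesssim J(2r)$, both on $\mathbb B_{2r}^+$ and on $\mathbb D_{2r}$. By Sobolev's inequality, the oscillation of $\tau-p\cdot X$ there is $\lesssim rJ(2r)^{1/2}$.

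If $\tau$ meets no jump point of $d$ on $\mathbb D_r$, then $\sigma$ is constant there, and we take $\mathbf c=p'$. Otherwise we take $\mathbf c=0$ and must show $|p'|^2\lesssim J(2r)$. Suppose $|p'|^2$ exceeds a large multiple of $J(2r)$. Then $\tau$ lies above the jump point on a fixed fraction of $\mathbb D_{2r}$, and below it on another fixed fraction. The values of $2\pi\sigma$ on these two sets differ by at least $\beta_0$. Hence $J(2r)\gtrsim\beta_0^2\gtrsim|p'|^2$, which proves the claim.

For $S(r)=\sum_{m\ge0}J(2^{-m}r)$ we now have $S(2)\lesssim1$ and
$$S(r/2)\le C\big(S(2r)-S(r/2)\big)+Cr.$$
Iteration gives $S(r)\lesssim r^{2\alpha}$ for some $\alpha>0$. Campanato's criterion, applied to the trace of $\nabla\tau$, finishes the proof. ∎

In particular $\sigma$ is continuous for every $\beta\ge0$, and (2.1) holds at every point.

## III. REMOVING AND ADDING AN ELECTRON

Put $L=N^{1/2}$. From now on the unit of length is $L^{-1}$ and the unit of energy is $L$. Then
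$$H_n=\sum_j\big(Lh_j+V(x_j)\big)+\sum_{i<j}W(x_i-x_j),\qquad h=h_\beta,\quad V=Lv(\cdot/L).$$
We write $\sigma(x)$ for $\sigma_\mu(x/L)$, so that
$$\sigma\sim e=\mu-L^{-1}(V+W*\sigma).$$
The bounds $\sigma\lesssim1$ and $|\nabla W*\sigma|\lesssim1$ are unchanged. In these units, define
$$\mu_n=(E_n-E_{n-1})/L,\qquad\mu_0=0,\qquad O_i(x)=V(x)+\sum_{j\ne i}W(x-x_j).$$
Let $\gamma$ and $\rho$ be the one-body density matrix and the density of a ground state $\psi$ of $H_n$. We abbreviate $\Pi=i\nabla-A$ and $\|f\|_\psi=(\mathbb E|f|^2)^{1/2}$.

The next lemma is a many-body substitute for the TF equation.

**4. LEMMA (Local variational inequality).** *Let $\sigma_0\sim e_0$ and $\mu$ be numbers. Put*
$$t=L(\mu-e_0),\qquad\varepsilon=L\max\{\mu_n-\mu,\ \mu-\mu_{n+1},\ 0\}.$$
*For every real Schwartz function $\chi$,*
$$L\mathcal R+\mathbb E\sum_i\chi(x_i)^2\big(O_i(x_i)-t\big)-\sigma_0\int\chi^2(V+W*\rho-t)\le\int\big(L|\nabla\chi|^2+\varepsilon\chi^2\big)(\rho+\sigma_0),\tag{3.1}$$
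*where*
$$\mathcal R={\rm Tr}\,\gamma\chi(h-e_0)_+\chi+{\rm Tr}\,(1-\gamma)\chi(h-e_0)_-\chi\ \ge0 .$$

*Proof.* We start from the two inequalities behind the extended Koopmans theorem [MPL]. Let $H'$ be $H_{n-1}$ acting on electrons $2,\dots,n$, and set
$$\mathsf F=n\,{\rm Tr}_{2,\dots,n}\,(E_n-H')|\psi\rangle\langle\psi| .$$
For $n=0$ take $\mathsf F=\gamma=0$. The operator $\mathsf F$ is self-adjoint and trace class, and $H'\ge E_{n-1}$ gives
$$\mathsf F\le L\mu_n\gamma.\tag{3.2}$$
By the Schrödinger equation,
$${\rm Tr}\,M\mathsf F=n\langle M_1\psi,(Lh_1+O_1(x_1))\psi\rangle$$
for bounded self-adjoint $M$ preserving the form domain.

For $f$ in the one-body form domain, expanding the antisymmetrization in $a^*(f)\psi$ gives
$$L\mu_{n+1}\langle f,(1-\gamma)f\rangle\le\langle a^*(f)\psi,(H_{n+1}-E_n)a^*(f)\psi\rangle=\langle f,(Lh+V+W*\rho-\mathsf X-\mathsf F)f\rangle.\tag{3.3}$$
The exchange operator $\mathsf X$ has kernel $W(x-x')\gamma(x,x')$. It is nonnegative because $W$ is positive definite, and we drop it.

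Choose $c\in[0,1]$ so that $\gamma_0=\mathbf 1(h<e_0)+c\,\mathbf 1(h=e_0)$ has density $\sigma_0$. Take the trace of (3.2) against $\chi(1-\gamma_0)\chi$ and of (3.3) against $\chi\gamma_0\chi$. Adding the results, we find
$${\rm Tr}\,\chi^2(\mathsf F-L\mu\gamma)\le{\rm Tr}\,\chi\gamma_0\chi\,(Lh+V+W*\rho-L\mu)+\varepsilon\int\chi^2(\rho+\sigma_0).$$
Now use $\chi h\chi=\frac12(\chi^2h+h\chi^2)+|\nabla\chi|^2$ on both sides, together with $\gamma_0(h-e_0)=-(h-e_0)_-$. This gives (3.1). ∎

**5. LEMMA (A priori bounds).** *Let $n\le4N$.*

*(a) $0\le\mu_n\lesssim1$.*

*(b) For some constant $R\ge1$,*
$$\mathbb E\sum_i\mathbf 1(|x_i|\ge RL)\,e^{|x_i|}\big(1+O_i(x_i)\big)\lesssim1.$$

*(c) Let $n\ge2$. Suppose $\omega(x_1,\dots,x_n)>0$ is bounded, symmetric in $x_3,\dots,x_n$, and satisfies $|\nabla\omega|\lesssim(1+\beta)^{1/2}\omega$. Then*
$$\int\omega|\Pi_1\psi|^2\lesssim(1+\beta)\,\mathbb E\,\omega .$$

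*(d) If $\beta\le1$, then $\|\hat\rho(\mathbb D_1(y))\|_\psi\lesssim1$ for all $y$.*

*Proof.* (a) Positivity is clear. It suffices to bound $\mu_{n+1}$ when $\mu_{n+1}\ge\mu_n$. Use (3.1) with $\mu=\mu_{n+1}$, so that $\varepsilon=0$. Take a cutoff $0\le\chi\le1$ on scale $L$, and a constant $\sigma_0$ with $\sigma_0\int\chi^2=5N$. Then $t\,(5N-\int\chi^2\rho)\lesssim L^3$, so $t\lesssim L$. Since $e_0\le4\pi\sigma_0$, the bound follows.

(b) For bounded Lipschitz $f$,
$$\langle f\psi,(H_n-E_n)f\psi\rangle=L\,\mathbb E|\nabla f|^2.\tag{3.4}$$
Take truncations of $f=e^{|x_1|}$ and use $H_n\ge O_1+E_{n-1}$. This gives $\mathbb E f^2(O_1-L\mu_n-L)\le0$. The last factor is at least $(1+O_1)/2$ for $|x_1|\ge R_0L$, if $R_0$ is a large constant. Hence
$$\mathbb E\sum_i\mathbf 1(|x_i|\ge R_0L)\,e^{2|x_i|}(1+O_i)\lesssim L^3e^{2R_0L},$$
and $R=3R_0$ works.

(c) Take $f=\omega^{1/2}$ in (3.4), and use $H_n\ge Lh_1+E_{n-2}$ and (a).

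(d) Let $\chi=e^{-|x-y|}$. For any $T>0$,
$$\chi^2\le\chi\mathbf 1(h\le T)\chi+T^{-1}\chi h\chi.$$
Insert this for the first factor in $I=\mathbb E\sum_{i\ne j}\chi(x_i)^2\chi(x_j)^2$, and put $S=\sum_j\chi(x_j)^2$. The Pauli principle and (c) give
$$I\le C(1+T)\,\mathbb ES+CT^{-1}I.$$
For large $T$ it follows that $\mathbb ES^2\lesssim\mathbb ES$, and so $\mathbb ES^2\lesssim1$. ∎

We fix $\mu_{\max}$ larger than $\mu^{\rm TF}$ and all these $\mu_n$. We also enlarge $R$ so that every $\sigma$ is supported in $\mathbb D_{RL}(0)$. For bounded $N$ both theorems are now immediate, so we take $N$ large.

## IV. A WEIGHTED ELECTROSTATIC INEQUALITY AND THE ADDITION ENERGY

Split the Coulomb kernel as $W=G+Y$, where $Y(X)=e^{-|X|}/|X|$. Then
$$0<G\le G(0)=1,\qquad G=(4\pi)^{-1}Y*W\ \text{ in }\mathbf R^3,\qquad-\Delta(1-\Delta)G=4\pi\delta_0.$$
The following is a weighted form of the positivity underlying Onsager's lemma [OL].

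**6. LEMMA (Weighted positivity).** *Let $k>0$ be smooth on $\mathbf R^3$, with $\nabla^mk=O(|X|^{-1-m})$ for $m\le2$. Suppose $|\nabla k|\le k/2$ and $|\Delta k|\le k/2$, and write $-\Delta k=q_+-q_-$ with $q_\pm\ge0$. If $\nu$ is a finite signed measure of compact support and $u=G*\nu$, then*
$$4\pi\int ku\,d\nu\ \ge\ \tfrac12\int k|\nabla u|^2+\tfrac14\int q_+u^2-\tfrac34\int q_-u^2.\tag{4.1}$$

*Proof.* After integration by parts the left side equals
$$\int k|\nabla u|^2-\tfrac12\int u^2\Delta k+\int k(\Delta u)^2+\int(2\nabla k\cdot\nabla u+u\Delta k)\,\Delta u .$$
The last integrand is at most $\frac12k|\nabla u|^2+k(\Delta u)^2+\frac14|\Delta k|u^2$ in absolute value. ∎

From now on
$$\nu=\hat\rho-\sigma,\qquad u=G*\nu,\qquad u^0=W*\nu=(1-\Delta)u.$$
The function $u^0$ is harmonic off the plane. Average it against a smooth radial bump of radius $z/2$, and move the derivatives onto the bump. For $z\ge1$ and $m=0,1$ this gives
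$$|u^0(y,z)|^2\lesssim z^{-3}\int_{\mathbb B_{2z}(y)}u^2,\qquad|\nabla^m\nabla'u^0(y,z)|^2\lesssim z^{-3-2m}\int_{\mathbb B_{2z}(y)}|\nabla'u|^2.\tag{4.2}$$

**7. LEMMA (Control on large scales).** *Uniformly in $\beta$,*
$$|\mu_N-\mu^{\rm TF}|+|\mu_{N+1}-\mu^{\rm TF}|\lesssim L^{-1/2}.\tag{4.3}$$
*For $n=N$, $\mu=\mu^{\rm TF}$, $y\in\mathbf R^2$ and $z\ge L^{1/2}$,*
$$\mathbb E\Big[z^{-1}\int_{\mathbb B_z(y)}|\nabla u|^2+u^0(y,z)^2\Big]\lesssim L^{3/2}.\tag{4.4}$$

*Proof. Step 1. (An estimate for general $n$ and $\mu$):* Let $n\le3N$, $0\le\mu\le\mu_{\max}$ and $z\ge L^{1/2}$. Set
$$k(X)=(|X-y|^2+z^2)^{-1/2},$$
and note that $\int k\sigma\lesssim L$. Choose a smooth even $\chi$, supported in $\mathbb D_{\sqrt L}(0)$, with $\int\chi^2=1$ and $L\int|\nabla\chi|^2\lesssim1$.

Apply (3.1) with $\chi(\cdot-y')$, $\sigma_0=\sigma(y')$ and $e_0=e(y')$. Drop $\mathcal R$ and integrate against $k(y')\,dy'$. Put
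$$k^w=k(\cdot-w),\qquad\nu^w=\hat\rho-\sigma(\cdot-w),\qquad u^w=G*\nu^w.$$
The result says that the average of
$$\mathbb E\iint_{x\ne x'}k^w(x)W(x-x')\,d\nu^w(x)\,d\nu^w(x')+\mathbb E\int k^w\,\big(V-V(\cdot-w)\big)\,d\nu^w\tag{4.5}$$
with respect to $\chi(w)^2dw$ is $\lesssim(1+\varepsilon)(L+\int k\rho)$.

Insert $W=G+Y$ in the first term. The parts of the $Y$ interaction between like charges are positive. The cross terms and the omitted diagonal of $G$ are $O(\int k\rho)$. So the first term is at least $\mathbb E\int k^wu^w\,d\nu^w-C\int k\rho$.

In the second term expand $V$ in $w$. Use that $\chi$ is even, $|w|^2\le L$ and $|\nabla k|\le k/z$. Up to powers of $1+|x|/L$, which Lemma 5(b) controls, we have $|\nabla V|\lesssim1$ and $|\nabla^2V|\lesssim1/L$. The average of this term is thus $O\big((1+L/z)(L+\int k\rho)\big)$.

Finally, $-\Delta k^w$ is positive, and is $\gtrsim z^{-3}$ on $\mathbb B_{2z}(y)$. Lemma 6 therefore yields
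$$\int\chi(w)^2\,\mathbb E\Big[\int k|\nabla u^w|^2+z^{-3}\int_{\mathbb B_{2z}(y)}(u^w)^2\Big]dw\lesssim\Big(1+\varepsilon+\frac Lz\Big)\Big(L+\int k\rho\Big).\tag{4.6}$$

*Step 2. (The chemical potential):* We do not know that $E_n$ is convex in $n$. Call $n$ *good* if $\mu_{n+1}\ge\mu_n-1/L$. For good $n$ and $\mu\in\{\mu_n,\mu_{n+1}\}$ we have $\varepsilon\le1$.

Take $y=0$ and $z=L$ in (4.6). Let $\vartheta$ be a smooth cutoff on scale $L$ that equals 1 on $\mathbb B_{2RL}(0)$. Then
$$4\pi\int\vartheta\,d\nu^w=\int\nabla u^w\cdot\nabla(1-\Delta)\vartheta,\qquad\|\nabla(1-\Delta)\vartheta\|_2\lesssim L^{1/2}.$$
With Lemma 5(b), this gives $|n-N\lambda(\mu)|\lesssim L^{3/2}$.

By Lemma 5(a), a run of consecutive indices that are not good has length $O(L)$. Given $1\le n\le2N$, let $n_1<n\le n_2$ be the nearest good indices; note that 0 is good. Then $\mu_{n_1+1}\ge\mu_n\ge\mu_{n_2}$. Since $\lambda$ is monotone,
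$$|\lambda(\mu_n)-n/N|\lesssim L^{-1/2}\qquad\text{for all }1\le n\le2N.\tag{4.7}$$
Lemma 3(b) now gives (4.3).

*Step 3. (The potential):* For $n=N$ and $\mu=\mu^{\rm TF}$, Step 2 gives $\varepsilon\lesssim L^{1/2}$. By Lemma 3(a), $|u-u^w|\lesssim L^{1/2}$. Lemma 6, applied to $\nu-\nu^w$, then gives $\int k|\nabla(u-u^w)|^2\lesssim L^{3/2}$.

We also have $\int k\rho\lesssim L+\|u^0(y,z)\|_\psi$. Thus (4.6) and (4.2) bound the left side of (4.4) by $CL^{1/2}(L+\|u^0(y,z)\|_\psi)$. The last term can be absorbed on the left. ∎

In the original units (4.3) gives (2.3). Summing the $\mu_n$ with the help of (4.7) also recovers the energy asymptotics of [LSY1].

## V. MOVING CHARGE WITHIN THE LANDAU LEVELS

Henceforth $n=N$ and $\mu=\mu^{\rm TF}$. Lemma 7 is too weak on small scales, where we need bounds on potential *differences*. We obtain them from the fact that moving charge to a nearby place cannot lower the energy.

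Fix a scale $1\le s\le L^{4/5}$. For $y\in\mathbf R^2$ define
$$\langle x\rangle=(1+|x-y|^2/s^2)^{1/2},\qquad g(x)=g_y(x)=e^{-2|x-y|^2/s^2},$$
$$Z=\big(1+|\nabla(W*\hat\rho)(y,s)|^2\big)^{1/2},\qquad\mathcal P=\mathcal P(s)=\sup_y\mathbb EZ^2 .$$
The vertical component of the field at height $s$ counts the nearby electrons:
$$\sum_j\langle x_j\rangle^{-3}\le s^2Z.\tag{5.1}$$

Let $|y|\le3RL$ and $w_s(x)=W(x,s)$. Expanding $w_s(x-x_j)$ to first order about $x=y$, we can write
$$O_i(x)=c_i+l_i(x)+\sum_{j\ne i}\Theta(x,x_j),\qquad c_i=V(y)+\sum_{j\ne i}w_s(y-x_j).\tag{5.2}$$
Here $l_i$ is $V(x)-V(y)$ plus the linear terms. Neither $c_i$ nor the function $l_i$ depends on $x_i$. We have $|l_i(x)|\lesssim sZ\langle x\rangle^C$ and
$$\Theta(x,x')=(W-w_s)(x-x')+O\big(s^{-1}\langle x\rangle^5\langle x'\rangle^{-3}\big),\qquad|\Theta(x,x')|\lesssim\big(W(x-x')+s^{-1}\big)\langle x\rangle^5\langle x'\rangle^{-3}.\tag{5.3}$$
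The same decomposition, with all $j$ included, holds for $V+W*\hat\rho$.

We first record what the kinetic energy alone tells us. For $\delta>0$ define the operators
$$\mathsf n_y=\frac{\sum_ig(x_i)^2}{\int g^2},\qquad\mathsf n_y^-=\frac{\sum_i\big(g\,\mathbf 1(h\le e(y)-\delta)\,g\big)_i}{\int g^2}.$$
Clearly $0\le\mathsf n_y^-\le\mathsf n_y$. The Pauli principle gives $\mathsf n_y^-\le d(e(y)-\delta)$.

**8. LEMMA (Levels away from the Fermi energy).** *For every $\beta\ge0$ and $|y|\le3RL$,*
$$d(e(y)-\delta)-\frac{C\eta}\delta\le\langle\psi,\mathsf n^-_y\psi\rangle\le\mathbb E\,\mathsf n_y\le d(e(y)+\delta)+\frac{C\eta}\delta,\tag{5.4}$$
*where $\eta=s^{-2}\big(1+\int|\nabla g|^2\rho\big)+L^{-1/5}\mathcal P(s)$.*

*Proof.* Use (3.1) with $\chi=g$, $\sigma_0=\sigma(y)$ and $e_0=e(y)$. Then $\varepsilon\lesssim L^{1/2}$ and $c_i-t=u^0(y,s)+O(s)$.

The semigroup property of $P_z$ gives $\|\partial_zu^0(y,z)\|_\psi\lesssim\mathcal P^{1/2}$ for $z\ge s$. Together with (4.4), this yields $\|u^0(y,s)\|_\psi\lesssim L^{3/4}\mathcal P^{1/2}$.

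Insert (5.2) in (3.1), and drop the positive terms $(W-w_s)(x_i-x_j)$. By (5.1) and (5.3),
$$L\mathcal R\lesssim L\Big(1+\int|\nabla g|^2\rho\Big)+s^2(L^{3/4}+s)\mathcal P .$$
Hence $\mathcal R\lesssim s^2\eta$, and (5.4) follows from the definition of $\mathcal R$. ∎

In a compressible strip (5.4) leaves the filling of one Landau level undetermined. For the rest of this section let $\beta\ge\beta_0$ and $s\ge s_0$, where $s_0$ is a sufficiently large constant.

An ordinary cutoff on scale $s$ costs kinetic energy $L/s^2$ per electron, which is too much. We therefore use a cutoff that commutes with $h$. Let $\Gamma_0$ have the kernel
$$\Gamma_0(x,x')=\frac1{\pi\ell^2}\exp\Big(-\frac{|x-x'|^2}{\ell^2}-\frac{|x+x'|^2}{4s^2}\Big),\qquad\ell=\frac4{\beta s}.$$
For $\beta s^2>2$, Mehler's formula shows that $\Gamma_0$ is a multiple of $e^{-t(-\Delta+A^2)}$, with $\tanh(\beta t/2)=2/(\beta s^2)$. Since $\Pi^2$ differs from $-\Delta+A^2$ by a multiple of the angular momentum, $\Gamma_0$ commutes with $h$. So do the magnetic translations
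$$(T_a\phi)(x)=e^{ia\cdot A(x)}\phi(x-a).$$
Put $\Gamma=\Gamma_y=T_y\Gamma_0T_y^*$.

Below, $p$ denotes a positive measure on $\mathbf R^2$ with $\int e^{C\sqrt\beta|\xi|}dp(\xi)\lesssim1$ for each fixed $C$. It may change from line to line. A weight $\omega>0$ is *tempered* if $|\nabla\omega|\lesssim\sqrt\beta\,\omega$, and then $p*\omega\lesssim\omega$. We write $|\phi|_1=|\phi|+\beta^{-1/2}|\Pi\phi|$.

**9. LEMMA (Comparison with the ordinary cutoff).** *Fix $m>0$. Then*
$$|\Gamma\phi|\lesssim\langle x\rangle^{-m}\,p*|\phi|.\tag{5.5}$$
*Suppose $|O|\le\omega Q$, where $\omega$ is tempered and $Q(x)=1+(\sqrt\beta\,|x-x_0|)^{-1}$ for some $x_0$. Then both $\langle\Gamma\phi,O\Gamma\phi\rangle$ and $\langle\Gamma^2\phi,O\phi\rangle$ differ from $\int g^2O|\phi|^2$ by at most*
$$Cs^{-1/2}\int\langle x\rangle^{-m}\omega\,|\phi|_1^2.\tag{5.6}$$

*Proof.* We may take $y=0$. The bound (5.5) is evident from the kernel. Put $\phi_\xi(x)=e^{i\xi\cdot A(x)}\phi(x+\xi)$. Then
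$$|\phi_\xi(x)-\phi(x)|\le|\xi|\int_0^1|\Pi\phi(x+t\xi)|\,dt.$$
The Fourier transform of $(\pi\ell^2)^{-1}e^{-|\xi|^2/\ell^2}$ at $A(x)$ is $e^{-|x|^2/s^2}$. Therefore
$$(\Gamma-g)\phi(x)=\int\frac{e^{-|\xi|^2/\ell^2}}{\pi\ell^2}\,e^{-i\xi\cdot A(x)}\Big[e^{-|x+\xi/2|^2/s^2}\phi_\xi(x)-e^{-|x|^2/s^2}\phi(x)\Big]d\xi .$$
Since $\ell\sqrt\beta\lesssim1/s$, we obtain
$$|(\Gamma-g)\phi|\lesssim\langle x\rangle^{-m}\min\{p*|\phi|,\ s^{-1}p*|\phi|_1\}.$$
The same bound holds for $\Gamma^2-g^2=\Gamma(\Gamma-g)+(\Gamma-g)g$.

Replace the minimum by the geometric mean, and put $\tilde\omega=\langle x\rangle^{-m}\omega$. Both errors are then at most a constant times
$$s^{-1/2}\int\tilde\omega Q\,(p*|\phi|)^{3/2}(p*|\phi|_1)^{1/2}\lesssim s^{-1/2}\int\tilde\omega\,\big(Q^{4/3}\,p*|\phi|^2+p*|\phi|_1^2\big).$$
Move the convolutions onto the weights. This only translates the singularity of $Q$. Sobolev's inequality gives, uniformly in $x_0$,
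$$\int Q^{4/3}f^2\lesssim\int(f^2+\beta^{-1}|\nabla f|^2).$$
Apply this to $f=\tilde\omega^{1/2}|\phi|$ and use the diamagnetic inequality. ∎

Fix a real $\chi_0\in C_c^\infty(\mathbb D_1(0))$ with $\int\chi_0^2=1$. Let ${\rm Av}$ be the average over $a\in\mathbf R^2$ with density $s^{-2}\chi_0(a/s)^2$. Then
$${\rm Av}\,W(x\pm a)\lesssim s^{-1},\qquad{\rm Av}\,Y(x+ca)\lesssim s^{-2}e^{-|x|/(2s)}\quad(c=\pm1,\pm2).\tag{5.7}$$

**10. LEMMA (Translation inequality).** *Let $\theta=\alpha/16$, with $\alpha$ from Lemma 3(c). For all $\beta\ge\beta_0$, $s_0\le s\le L^{4/5}$ and $y\in\mathbf R^2$,*
$${\rm Av}\,\mathbb E\int g_y^2\,D_au\ d(D_a\nu)\ \le\ Cs^{3-\theta}\,\mathcal P(s).\tag{5.8}$$

The natural size of the left side is $s^3$, so the content of the lemma is the gain $s^{-\theta}$.

*Proof.* If $|y|>2RL$, the bound follows from $|u|\le2N$, Lemma 5(b) and the decay of $g_y$. So let $|y|\le2RL$.

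We measure the short-range repulsion by the finite number
$$\mathcal W=s^{-3}\sup_{y'}\mathbb E\sum_{i\ne j}\mathbf 1\big(|x_i-y'|\le s,\ |x_i-x_j|\le s\big)\,W(x_i-x_j).$$
Covering the plane by discs of radius $s$ and using (5.1), we find
$$\mathbb E\sum_{i\ne j}\langle x_i\rangle^{-3}\langle x_j\rangle^{-3}\big(W(x_i-x_j)+s^{-1}\big)\lesssim s^3(\mathcal P+\mathcal W).\tag{5.9}$$

Put $K=T_a\Gamma_y$ and $\mathcal A=\sum_iK_i$. Then $K^*=T_{-a}\Gamma_{y+a}$. Both $K$ and $K^*$ commute with $h$ and preserve the form domain. Since $\psi$ is a ground state,
$$0\le\langle\mathcal A\psi,(H_N-E_N)\mathcal A\psi\rangle+\langle\mathcal A^*\psi,(H_N-E_N)\mathcal A^*\psi\rangle .$$
This is a double commutator of the kind used in the single-mode theory of [GMP]. The kinetic energy drops out exactly. What remains is $0\le I_1+I_2$, where, in the sense of forms,
$$I_1={\rm Re}\sum_i\big(\langle K_i\psi,[O_i,K_i]\psi\rangle+\langle K^*_i\psi,[O_i,K^*_i]\psi\rangle\big),$$
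$$I_2={\rm Re}\sum_{i\ne j}\big\langle\psi,[K_j^*,[W(x_i-x_j),K_i]]\psi\big\rangle .$$

*Step 1. (One electron moves):* Freeze all variables except those of electron $i$, and call the resulting function $\phi$. Then
$$\langle K\phi,[O,K]\phi\rangle=\langle\Gamma\phi,O(\cdot+a)\Gamma\phi\rangle-\langle\Gamma^2\phi,O\phi\rangle,$$
and similarly for $K^*$. Insert (5.2). The constant $c_i$ cancels. We apply Lemma 9 to the other terms, which occur with shifts $a'\in\{0,\pm a\}$.

For $l_i(\cdot+a')$ use the weight $\omega=CsZ\langle x_i\rangle^C$. We have $\sum_j|\nabla_jZ|^2\lesssim s^{-6}\sum_j\langle x_j\rangle^{-3}\le Z$. So the weight is tempered, and Lemma 5(c) removes the gradient from (5.6). The total error is $\lesssim s^{1/2}\,\mathbb E\,Z\sum_i\langle x_i\rangle^{-3}\le s^{5/2}\mathcal P$.

For $\Theta(\cdot+a',x_j)$ use
$$\omega=C\langle x_i\rangle^5\langle x_j\rangle^{-3}\big(w_{1/\sqrt\beta}(x_i+a'-x_j)+s^{-1}\big).$$
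Lemma 5(c) applies again. By (5.7) and (5.9), the averaged total error is $\lesssim s^{5/2}(\mathcal P+\mathcal W)$.

Thus ${\rm Av}\,I_1={\rm Av}\,I_0+O\big(s^{5/2}(\mathcal P+\mathcal W)\big)$, where
$$I_0=\mathbb E\sum_i\Big[g(x_i)^2\,D_aO_i(x_i)+g(x_i-a)^2\,D_{-a}O_i(x_i)\Big].$$

*Step 2. (Two electrons move):* We claim that
$$|{\rm Av}\,I_2|\lesssim s^{5/2}(\mathcal P+\mathcal W).\tag{5.10}$$
The average over $a$ is essential here. Consider the pair $(1,2)$, write $W=G+Y$, and put $\Omega=\langle x_1\rangle^{-3}\langle x_2\rangle^{-3}$.

By (5.5), each of the four terms of the double commutator with $Y$ is bounded by $C\int\Omega\,Y(x_1-x_2)ff'$. Here $f$ is a $p$-average of $|\psi|$, displaced so that $x_1-x_2$ changes by $\pm a$ or $\pm2a$. The function $f'$ is either of the same kind or equal to $|\psi|$.

Average over $a$ and sum over pairs. By (5.7), $\int\Omega Yf^2$ contributes $O(s^2\mathcal P)$. By (5.9), $\int\Omega Y|\psi|^2$ contributes $O(s^3(\mathcal P+\mathcal W))$. The Schwarz inequality proves (5.10) for $Y$.

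On the plane $G$ is positive definite with $G(0)=1$, so it is a probability average of plane waves. Let $\mathsf E$ be multiplication by $e^{iq\cdot x}$. For the interaction $\mathsf E_1\mathsf E_2^*$, the double commutator has expectation $\langle[\mathsf E,K]_2\psi,[\mathsf E,K]_1\psi\rangle$. Moreover
$$[\mathsf E,K]=T_a(e^{iq\cdot a}\mathsf E\Gamma-\Gamma\mathsf E).$$
The average over $a$ is therefore a sum of four terms $\langle\Xi_2,\mathcal T\,\Xi_1\rangle$, where
$$\mathcal T={\rm Av}\,e^{iq'\cdot a}(T_a^*)_2(T_a)_1,\qquad q'\in\{0,\pm q\}.$$
The vectors $\Xi_j$ do not depend on $a$. They satisfy $|\Xi_j|\lesssim\langle x_j\rangle^{-3}p*|\psi|$, with convolution in $x_j$.

The operator $\mathcal T$ leaves $x_1+x_2$ fixed. In the variable $\xi=x_1-x_2$ its kernel is
$$\frac1{4s^2}\,\chi_0\Big(\frac{\xi-\xi'}{2s}\Big)^2e^{iq'\cdot(\xi-\xi')/2}\ e^{-i\xi'\cdot A(\xi)/2}.$$
The last factor is the kernel of a rescaled and rotated Fourier transform, whose norm is $C/\beta$. The rest is a superposition of plane waves in $\xi-\xi'$ with total weight $Cs^{-2}$. Hence $\|\mathcal T\|\lesssim s^{-2}$, uniformly in $q'$.

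Also, $\mathcal T$ moves each electron by at most $s$. Dividing $\mathbf R^4$ into cubes of side $s$, we get $|\langle\Xi_2,\mathcal T\,\Xi_1\rangle|\lesssim s^{-2}\,\mathbb E\,\Omega$. The sum over pairs is $O(s^2\mathcal P)$. This proves (5.10), and so
$$-{\rm Av}\,I_0\le Cs^{5/2}(\mathcal P+\mathcal W).\tag{5.11}$$

*Step 3. (The short-range repulsion):* Insert (5.2) in $I_0$. By (5.1), (5.3) and (5.7),
$${\rm Av}\,I_0\le-\mathbb E\sum_{i\ne j}g(x_i)^2(W-w_s)(x_i-x_j)+Cs^3\mathcal P .$$
At distances up to $s$ we have $W-w_s\ge W/4$. Combine this with (5.11) and take the supremum over $y$, using Lemma 5(b) for $|y|>2RL$. We get $\mathcal W\lesssim\mathcal P+s^{-1/2}\mathcal W$. For large $s_0$, therefore, $\mathcal W\lesssim\mathcal P$.

Now put $\Phi=V+G*\hat\rho$, so that
$$O_i(x)=\Phi(x)-G(x-x_i)+\sum_{j\ne i}Y(x-x_j).$$
In ${\rm Av}\,I_0$ the terms with $G(x-x_i)$ contribute $O(s^2\mathcal P)$. So do the shifted $Y$ terms, by (5.7). The unshifted $Y$ terms are negative. Hence (5.11) gives
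$${\rm Av}\,\mathbb E\int g^2\,D_a\Phi\ d(D_a\hat\rho)\le Cs^{5/2}\mathcal P.\tag{5.12}$$

*Step 4. (Subtracting the TF solution):* On the plane $u=\Phi+Le-L\mu+Y*\sigma$. The integral in (5.8) therefore exceeds the one in (5.12) by
$$\int g^2D_a(Y*\sigma)\,d(D_a\hat\rho)-\int g^2\,D_au\,D_a\sigma+L\int g^2\,D_ae\ d(D_a\hat\rho).$$
The first term is $O(s^2Z)$.

For the second term, note that $s/L\le s^{-1/4}$, so Lemma 3(c) gives $|D_a\sigma|\lesssim s^{-\theta}$. By (5.1)–(5.3) and Lemma 3(a), $\int g^2|D_au|\lesssim s^3Z$. The second term is thus $O(s^{3-\theta}Z)$.

For the third term put $\mathbf f=L\nabla e(y)$, which is bounded. By Lemma 3(c),
$$L\,D_ae(x)=a\cdot\mathbf f+O(s^{1-\theta}\langle x\rangle^C).$$
It remains to estimate
$$(a\cdot\mathbf f)\,\big(\mathbb E\,\mathsf n_{y+a}-\mathbb E\,\mathsf n_y\big)\int g^2.$$
If $|\mathbf f|\le s^{-\theta}$, this is $O(s^{3-\theta}\mathcal P)$.

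If $|\mathbf f|>s^{-\theta}$, we show that $y$ lies in an incompressible region. By Lemma 3(c), $L\nabla e$ stays within $|\mathbf f|/2$ of $\mathbf f$ on a disc of radius $cLs^{-\theta/\alpha}$ about $y$. Since $\theta+\theta/\alpha\le1/8$, the function $e$ takes on this disc every value within $3\delta$ of $e(y)$, where $\delta=c's^{-1/8}$. None of these values is a jump point of $d$, since otherwise $\sigma$ would be discontinuous. Hence $d=\sigma(y)$ on that interval.

Moreover $|e(y+a)-e(y)|\le Cs^{-1/4}\le\delta$. Apply Lemma 8 at $y$ and at $y+a$, with $\eta\lesssim s^{-1/4}\mathcal P$. Both $\mathbb E\,\mathsf n_y$ and $\mathbb E\,\mathsf n_{y+a}$ equal $\sigma(y)+O(s^{-1/8}\mathcal P)$, and (5.8) follows. ∎

## VI. PROOF OF THE LIMIT THEOREMS

In our present units the disc $\mathbb D$ of Theorem 1 has radius $1\le r\le L$, and $\mathcal D=r^{-2}\nu(\mathbb D)$.

*Case 1. ($\beta\ge\beta_0$):* We pass from large scales to small ones, as is done for classical gases in [AS, PS]. Instead of their screening construction we use difference quotients, in the spirit of elliptic regularity theory and of the estimates for $\sqrt{-\Delta}$ in [CTV]. Define
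$$\mathcal F(s)=s^{-3}\sup_y\mathbb E\int_{\mathbb B_s(y)}|\nabla'u|^2,\qquad M=\sup_{s\ge s_0}s^\theta\mathcal F(s).$$
For $s\ge L^{4/5}$, (4.4) gives
$$\mathcal F(s)\lesssim L^{3/2}s^{-2}\le s^{-1/8}.\tag{6.1}$$
In particular $M$ is finite. We shall show that $M\lesssim1$. The constants in (6.2)–(6.4) do not grow when $s_0$ is increased.

By (4.2), for $z\ge s_0$,
$$\|\nabla'u^0(y,z)\|_\psi+z\|\nabla\nabla'u^0(y,z)\|_\psi\lesssim M^{1/2}z^{-\theta/2}.$$
Harmonicity gives the same bound for $z\,\partial_z^2u^0$. Integrating $\partial_z^2u^0$ from infinity, we obtain
$$\|\nabla u^0(y,z)\|_\psi^2\lesssim Mz^{-\theta},\qquad\mathcal P(s)\lesssim1+Ms^{-\theta}.\tag{6.2}$$

Now let $s_0\le s\le L^{4/5}$ and $b\ge2$. Set
$$k_0(X)=(|X|^2+s^2)^{-1/2}-(|X|^2+b^2s^2)^{-1/2}=\int_s^{bs}\frac{t\,dt}{(|X|^2+t^2)^{3/2}},$$
and let $k$ be the horizontal convolution of $k_0$ with $g_y^2/\int g_y^2$. The integral formula shows that $k$ satisfies the hypotheses of Lemma 6 when $s_0$ is large.

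Take $q_\pm$ from the two terms of $k_0$. Then $k\gtrsim s^{-1}$ and $q_+\gtrsim s^{-3}$ on $\mathbb B_s(y)$, while
$$q_-(X)\lesssim(bs)^2(|X-y|^2+b^2s^2)^{-5/2}.$$
These bounds are uniform in $b$. On the plane, $k$ is a superposition of the functions $g_{y'}^2$ with total weight $O(b/s)$. Lemma 6, applied to $D_a\nu$, and Lemma 10 therefore give
$${\rm Av}\,\mathbb E\int_{\mathbb B_s(y)}\Big(\frac{|\nabla D_au|^2}s+\frac{|D_au|^2}{s^3}\Big)\lesssim{\rm Av}\,\mathbb E\int q_-|D_au|^2+bs^{2-\theta}\mathcal P(s).\tag{6.3}$$

To bound the right side, use $|D_au(X)|^2\le s^2\int_0^1|\nabla'u(X+ta)|^2dt$ and divide space into dyadic shells. The first term is at most a constant times
$$s^2\sum_{m\ge0}4^{-m}\mathcal F(2^mbs)\lesssim s^2M(bs)^{-\theta}.$$

To bound the left side from below, integrate by parts in $a$:
$$\nabla'u=-{\rm Av}\,\nabla'D_au-\int\nabla_a\big(s^{-2}\chi_0(a/s)^2\big)\,D_au\ da .$$
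It follows that $|\nabla'u|^2\lesssim{\rm Av}\,(|\nabla D_au|^2+s^{-2}|D_au|^2)$. So the supremum over $y$ of the left side of (6.3) is $\gtrsim s^2\mathcal F(s)$.

Together with (6.1) and (6.2), these estimates yield
$$M\le Cb^{-\theta}M+Cb\,(1+Ms_0^{-\theta}).\tag{6.4}$$
Choose first $b$ and then $s_0$ so large that the total coefficient of $M$ on the right is at most $1/2$. Then $M\lesssim1$.

Since $-\partial_zu^0=2\pi P_z*\nu$, (6.2) now gives
$$\|P_z*\nu(y)\|_\psi\lesssim z^{-\theta/2}\qquad(z\ge s_0,\ y\in\mathbf R^2).\tag{6.5}$$
Taking $z=s_0$ shows that the conclusion of Lemma 5(d) also holds for $\beta\ge\beta_0$. This settles $r\le s_0^2$.

For larger $r$, take $z=r^{1/2}$ and put $f=\mathbf 1_{\mathbb D}-P_z*\mathbf 1_{\mathbb D}$. Then
$$\nu(\mathbb D)=\int_{\mathbb D}P_z*\nu+\int f\,d\nu.$$
At distance $t$ from $\partial\mathbb D$ we have $|f|\lesssim z/(z+t)$, and $|f|\lesssim r^2z/t^3$ if $t\ge r$. Summing over unit cells gives $\|\int f\,d\nu\|_\psi\lesssim rz\log r$. Hence $\|\nu(\mathbb D)\|_\psi\lesssim r^{2-\theta/4}$. This is Theorem 1(a), with $\theta_0=\theta/4$.

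*Case 2. ($\beta\le1$):* Here Lemma 8 suffices. Take $s=r^{1/2}$. By Lemma 5(d), $\int|\nabla g|^2\rho\lesssim1$. The same lemma and the bound $Z\le1+\sum_j(1+|x_j-y|^2)^{-1}$ give $\mathcal P(s)\lesssim(\log L)^2$. Thus $\eta\lesssim r^{-1/6}$.

Choose $\delta=r^{-1/12}$, and note that $d(e(y)\pm\delta)=\sigma(y)+O(\delta+\beta)$. For $|y|\le2RL$, (5.4) gives
$$\mathbb E\,\mathsf n_y\le\sigma(y)+C(\delta+\beta).$$
The lower bound in (5.4) controls the fluctuations. The map $t\mapsto(1+t)^{-1}$ reverses operator inequalities, and $0\le\mathsf n_y^-\le d(e(y)-\delta)$. Therefore
$$\mathbb E\,(1+\mathsf n_y)^{-1}\le\langle\psi,(1+\mathsf n_y^-)^{-1}\psi\rangle\le(1+\sigma(y))^{-1}+C(\delta+\beta).$$
Insert these two bounds in the identity
$$\frac{(\mathsf n-\sigma)^2}{1+\mathsf n}=(\mathsf n-\sigma)+(1+\sigma)^2\Big(\frac1{1+\mathsf n}-\frac1{1+\sigma}\Big).$$
The Schwarz inequality then gives
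$$\mathbb E|\mathsf n_y-\sigma(y)|\lesssim(\delta+\beta)^{1/2}.$$
For $|y|>2RL$ the same bound follows from Lemma 5(b).

Integrate over $y\in\mathbb D$. By Lemma 5(d), $\mathbb E|\hat\rho(\mathbb D)-\int_{\mathbb D}\mathsf n_y\,dy|\lesssim rs$. We conclude that
$$\mathbb E|\nu(\mathbb D)|\lesssim r^2(r^{-1/24}+\beta^{1/2}),$$
which is Theorem 1(b). ∎

*Proof of Theorem 2.* The bound (2.3) was proved in Sect. IV. Lemma 5(d) and Case 1 with $\beta_0=1$ give $\|\hat\rho(\mathbb D_1(y))\|_\psi\lesssim1$ for every $\beta\ge0$. Hence $\|\partial_zu^0(y,z)\|_\psi\lesssim1$ for $z\ge1$. Together with (4.4), this gives $\|u^0(y,z)\|_\psi\lesssim L^{3/4}$ for all $z\ge1$. In the original units this is (2.4). ∎
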